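\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\hcA}{\widehat{\mathcal A}}
\newcommand{\hcE}{\widehat{\mathcal E}}
\newcommand{\hcK}{\widehat{\mathcal K}}
\newcommand{\hE}{\widehat E}
\newcommand{\tE}{\widetilde E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\La}{\Lambda}
\newcommand{\rh}{\operatorname{Mod}_{rh}}
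\newcommand{\red}{\operatorname{red}}

\begin{document}

\title{Convergence of formal regular holonomic microdifferential systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we show that a formal holonomic microdifferential system with regular singularities is always convergent. Nothing is assumed about the singularities of its support. We also show that regularity cannot be omitted.

The cotangent bundle of a complex manifold $X$ carries the sheaf $\hcE_X$ of formal microdifferential operators and its subsheaf $\cE_X$ of convergent ones \cite{SKK}. They are modelled on the discrete valuation rings $\C[[t]]$ and
\[
A=\Big\{\sum a_kt^k\ \Big|\ |a_k|\le C^{k+1}k!\ \text{ for some }C\Big\}.
\]
Formal modules can be constructed order by order, but the link with $\cD_X$-modules and with microlocal perverse sheaves goes through $\cE_X$. The gap between the two is visible in the proof of the codimension-three conjecture by Kashiwara and Vilonen \cite{KaVi}. They first extend a system formally. Convergence then takes a second argument, based on Quillen's conjecture and on Bungart's Oka principle. Taskinen and Vilonen \cite{TV} proved Cartan's theorems over $A$ as a first step towards a function theory which would handle the convergent case directly. We take up the question behind this: for regular holonomic systems, is there any difference between the two theories? As we recall it, the question is raised among the open problems of \cite[\S9]{KaVi}.

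Kashiwara and Kawai \cite{KK} proved in 1981 that formal morphisms between convergent regular holonomic systems converge. This leaves the existence of a convergent model for a given formal system. Along a smooth Lagrangian, existence follows from the classification by twisted local systems \cite{K1}. Theorem 1.9 of \cite{KaVi} propagates convergence across a set of codimension two, but assumes convergence outside that set. To our knowledge the problem was open even for $\dim X=2$, where the support is the conormal variety of an arbitrary plane curve. We prove the following (Theorem~\ref{main}).

\begin{thm*}
Let $\Omega\subset T^*X$ be open and disjoint from the zero section. The functor $\cM\mapsto\hcE_X\otimes_{\cE_X}\cM$ is an equivalence from the category of regular holonomic $\cE_X|_\Omega$-modules to the category of regular holonomic $\hcE_X|_\Omega$-modules.
\end{thm*}

Hence the microlocal Riemann--Hilbert correspondence \cite{Ad,W} holds for formal systems, and the codimension-three theorem for regular systems is a consequence of its formal version. For germs we prove more (Theorem~\ref{germs}). The coefficients of the operators may themselves be divergent Taylor series: if the support of a regular holonomic system converges, then so does the system.

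In the opposite direction we have (Theorem~\ref{counter}):

\begin{thm*}
There is a germ of a holonomic $\hcE_{\C^2}$-module, supported on the conormal bundles of two smooth curves, which is not obtained from any coherent $\cE_{\C^2}$-module by extension of scalars.
\end{thm*}

The proof of the main theorem involves no estimates of factorial type. We make the system still more formal by completing it at a point. A lattice then becomes a finite module over the ring of formal functions on $X$; this is a formal counterpart of a theorem of Kashiwara and Kawai \cite[Chapter V]{KK}. After an Euler transform the system embeds in a regular connection over that ring, and such a connection converges. To undo the completion we need infinitely many power series to converge on one and the same neighborhood. We obtain this by restricting to lines and using Hartogs' lemma.

Section~\ref{general} collects the results we quote and two elementary lemmas. In section~\ref{setup} we introduce three rings of operators and study lattices over them. The irregular example is in section~\ref{irregular}. In sections~\ref{connections} and~\ref{descent section} we pass from systems to connections and prove that these converge. Section~\ref{lines} contains the argument with lines, and section~\ref{main section} the proof of the main theorem.

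\section{Some general results}\label{general}

We always work away from the zero section. A lattice in a coherent $\cE_X$-module is a coherent $\cE_X(0)$-submodule which generates it. As in \cite[\S2]{KaVi}, a coherent module is \emph{regular holonomic} if locally it has a lattice $\cL$ such that $\cL/\cE_X(-1)\cL$ is killed by the reduced ideal of a conic Lagrangian variety. The same definitions apply to $\hcE_X$.

Connections are integrable unless we say otherwise. A connection is \emph{regular along} a prime divisor if, over the local ring of the generic point of the divisor, it has a lattice stable under logarithmic vector fields. A germ of a meromorphic connection is \emph{regular} if it is regular along each component of its polar divisor.

\begin{thm}[Deligne, {\cite[Chapter II]{D}}]\label{deligne}
The pull-back of a regular meromorphic connection by a holomorphic map germ whose image is not contained in the polar divisor is regular. If the polar divisor has normal crossings, a regular connection has a free lattice stable under logarithmic vector fields.
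\end{thm}

\begin{thm}[Kashiwara--Kawai, {\cite[Chapters II, V, VI]{KK}}]\label{kk}
{\rm(a)} A coherent $\cD_X$-submodule $\cN$ of a regular meromorphic connection is regular holonomic, and so is the $\cE_X$-module $\cE_X\otimes_{\cD_X}\cN$.

{\rm(b)} If $\cM$ and $\cM'$ are regular holonomic $\cE_X$-modules, then
\[
\operatorname{R}\mathcal Hom_{\cE_X}(\cM,\cM')\xrightarrow{\ \sim\ }\operatorname{R}\mathcal Hom_{\cE_X}(\cM,\hcE_X\otimes_{\cE_X}\cM').
\]
\end{thm}

We need two structure theorems for formal connections.

\begin{thm}[Turrittin--Levelt, see {\cite[\S2]{Ke}}]\label{turrittin}
Let $\kappa$ be a field of characteristic zero with commuting derivations $\partial_j$. Let $V$ be a finite dimensional vector space over $\kappa((y))$ with a connection for $y\partial_y$ and the $\partial_j$. Over a finite extension $\kappa'((y^{1/e}))$ there is a unique decomposition $V=\bigoplus_\phi e^\phi\otimes V_\phi$, with $\phi\in y^{-1/e}\kappa'[y^{-1/e}]$, in which each $V_\phi$ has a lattice stable under $y\partial_y$ and the $\partial_j$. The connection is regular if and only if only $\phi=0$ occurs.
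\end{thm}

\begin{thm}[G\'erard--Levelt \cite{GL}, see also {\cite[\S4]{Ke}}]\label{gl}
A finite module with connection over $\C[[y_1,\dots,y_m]][1/y_1\cdots y_l]$ which is regular along each $y_i=0$ has a basis in which the connection is $d+\sum_{i\le l}\Theta_i\,dy_i/y_i$. Here the $\Theta_i$ are constant matrices whose eigenvalues have real part in $[0,1)$.
\end{thm}

We use the following facts in one variable without comment. Regularity passes to subquotients and extensions, and it is not affected by ramification or completion. A formal horizontal morphism between convergent regular connections converges.

The next two lemmas are classical in substance. We include the proofs because we need the domains of convergence to be uniform.

\begin{lem}\label{euler}
Let $V$ be a polydisc centered at $0$, let $\Theta$ be a holomorphic matrix on $V$, and let $J\subset\C[[y]]$ be an ideal generated by monomials, possibly zero. Put $\vartheta=\sum y_i\partial_{y_i}$. If a formal vector $T$ satisfies $\vartheta T\equiv\Theta T$ modulo $J$, then $T$ is congruent modulo $J$ to a series which converges on $V$.
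\end{lem}

\begin{proof}
Fix a smaller polyradius $r$. The seminorm $\|\sum c_\alpha y^\alpha\|=\sum_{y^\alpha\notin J}|c_\alpha|r^\alpha$ is submultiplicative. The homogeneous parts satisfy $d\|T_d\|\le\sum_{j\le d}\|\Theta_j\|\,\|T_{d-j}\|$. Put $s_m=\sum_{d\le m}\|T_d\|$ and choose $d_0\ge2\|\Theta\|$. Summing over $d_0<d\le m$ gives $s_m-s_{d_0}\le s_m/2$. So the $s_m$ are bounded.
\end{proof}

\begin{lem}\label{hartogs}
Let $V\subset\C^n$ be open and non-empty and let $\varepsilon>0$. There is a ball $W'$ around $0$ with the following property. If $g\in\C[[x]]$ and $g(sw)$ converges for all $|s|<\varepsilon$ and $w\in V$, then $g$ is the Taylor series of a holomorphic function on $W'$.
\end{lem}

\begin{proof}
Recall Bernstein's inequality: a polynomial of degree $m$ bounded by $1$ on the ball $|w-w_0|\le r$ is bounded everywhere by $\max(1,|w-w_0|/r)^m$. Let $P_m$, $m\geq 1$, be the homogeneous parts of $g$. By Baire's theorem the plurisubharmonic functions $\frac1m\log|P_m|$ are uniformly bounded above on some ball, and hence on every compact set. Their upper limit is at most $-\log\varepsilon$ on $V$. Fix a closed ball in $V$, independently of $g$. By Hartogs' lemma \cite[Theorem 1.6.13]{H} we have $|P_m|\le(2/\varepsilon)^m$ on this ball for large $m$. Then $|P_m|\le(2c/\varepsilon)^m$ on the unit ball, where $c$ depends only on the fixed ball. We let $W'$ have radius $\varepsilon/2c$.
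\end{proof}

\subsection{An example}
It is well known that Theorem~\ref{kk}(b) fails for irregular systems. Let $X=\C$ and $t=\partial_z^{-1}$. The stalks of $\cE_X/\cE_Xz$ and $\hcE_X/\hcE_Xz$ are $A[t^{-1}]$ and $\C((t))$, with $z$ acting as $t^2\partial_t$. The series $u=\sum_{k\ge1}(k-1)!\,k!\,t^k$ satisfies $(1-\partial_zz^2)u=t$. So $u$ is killed by $z\partial_z(1-\partial_zz^2)$, although $u\notin A[t^{-1}]$. This concerns morphisms only. In section~\ref{irregular} we will see that in two variables the objects themselves can diverge.

\section{The set up}\label{setup}

We use coordinates $(x,z)=(x_1,\dots,x_n,z)$ on $X$ and work at the point $p=(0;dz)$. Put $t=\partial_z^{-1}$ and $\xi_j=\partial_{x_j}t$, so that $[z,t]=t^2$ and $[\xi_j,x_j]=t$. An operator of order at most zero has a symbol $\sum_{k\ge0}a_k(x,z,\xi)t^k$. We consider three rings $E(0)\subset\hE(0)\subset\tE(0)$ of such symbols, with the Leibniz product:
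\begin{itemize}
\item in $\tE(0)$ the $a_k$ are arbitrary formal power series;
\item in $\hE(0)=\hcE_X(0)_p$ they are holomorphic on a common neighborhood of $0$;
\item in $E(0)=\cE_X(0)_p$ they also satisfy $|a_k|\le C^{k+1}k!$ there.
\end{itemize}
Inverting $t$ gives rings $E\subset\hE\subset\tE$, and $R$ will stand for any one of them. The ring $R(0)$ is Noetherian and local, with maximal ideal $\fn$, and its $\fn$-adic completion is $\tE(0)$. The ideal $tR(0)$ is two-sided, and the quotient is $\C\{x,z,\xi\}$ or $\C[[x,z,\xi]]$.

The symbols which depend only on $(x,t)$ form a commutative subring $A_R\subset R(0)$. Let $W$ be a small ball in the $x$-space, and let $\cA_W$ and $\hcA_W$ be the sheaves of holomorphic functions with values in $A$ and in $\C[[t]]$. Then $A_R$ is $\cA_{W,0}$, $\hcA_{W,0}$ or $\C[[x,t]]$. These are regular local rings with completion $\C[[x,t]]$; see \cite[\S3]{KaVi} and \cite[\S3]{TV}. We write $O_R\subset A_R$ for $\C\{x\}$ in the first two cases and for $\C[[x]]$ in the third.

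We regard a conic Lagrangian germ $\La$ at $p$ as an $n$-dimensional analytic germ in the $(x,z,\xi)$-space on which $dz+\sum\xi_jdx_j$ vanishes. Let $I_\La\subset\C\{x,z,\xi\}$ be its reduced ideal. A lattice in a finitely generated $R$-module $M$ is a finitely generated $R(0)$-submodule $L$ with $M=L[t^{-1}]$. We call $L$ a \emph{$\La$-lattice} if $I_\La$ kills $L/tL$. Each $t^jL$ is then a $\La$-lattice, and $\La$ may be enlarged at will.

Let $\rh(R)$ be the category of finitely generated $R$-modules which have a $\La$-lattice for some $\La$. Note that $\La$ is analytic even when $R=\tE$. This category is closed under submodules and quotients, and extension of scalars gives functors
\begin{equation}\label{functors}
\rh(E)\longrightarrow\rh(\hE)\longrightarrow\rh(\tE).
\end{equation}
The first two categories consist of the germs at $p$ of regular holonomic systems.

Quantized contact transformations act compatibly on the three rings. By \cite[Corollary 1.6.4]{KK} we can use one to put a given $\La$ in \emph{generic position}, which means that $\La\cap\{x=z=0\}$ is a point. Then $\La$ is the conormal variety of a hypersurface $H\subset X$. As $dz$ vanishes on $\La\cap\{x=0\}$, this set is also a point. So $\La\to W$ is finite, and the reduced equation $f$ of $H$ can be taken to be a Weierstrass polynomial in $z$. We write $\Delta(x)\ne0$ for its discriminant.

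\begin{lem}\label{finite}
Let $L$ be a finitely generated $R(0)$-module such that $L/tL$ is finite over $O_R$. Then $L$ is finite over $A_R$, and
\[
\tE(0)\otimes_{R(0)}L=\varprojlim L/\fn^kL=\C[[x,t]]\otimes_{A_R}L.
\]
\end{lem}

\begin{proof}
Take a finite presentation of $L$, reduce it modulo $\fn^k$, and pass to the limit. All the spaces are finite dimensional, so this gives the first equality. For $R=\tE$ it shows that $L$ is separated, and finiteness follows from Nakayama's lemma for complete rings. For $R=E$ and $R=\hE$ finiteness is the usual consequence of the division theorem of \cite{SKK}; see \cite[\S4]{KaVi}. Finally, $(x,t)R(0)$ is a two-sided ideal. So $(x,t)^kL$ is an $R(0)$-submodule of finite codimension contained in $\fn^kL$, and the two filtrations are cofinal.
\end{proof}

For $R=E$ and $R=\hE$ the same references give a statement about sheaves: the direct image on $W$ of a representative of $L$ is a coherent module over $\cA_W$ or $\hcA_W$, with stalk $L$ at the origin.

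\begin{lem}\label{saturation}
Let $M$ be an $R$-module with a lattice $L$ which is finite over $A_R$. Then $M$ is torsion free over $A_R$. The set
\[
L^s=\{u\in M\mid gu\in L\text{ for some non-zero }g\in O_R\}
\]
is a lattice, and $L^s/tL^s$ is torsion free over $O_R$. If $I_\La\cdot(L/tL)$ is an $O_R$-torsion module, then $L^s$ is a $\La$-lattice.
\end{lem}

\begin{proof}
The operators $\partial_{x_j}$ and $t^{-2}z$ define a connection in $(x,t)$ on the finite $A_R[t^{-1}]$-module $M$. So the annihilator of its torsion submodule is a non-zero ideal stable under all partial derivatives. Such an ideal contains a unit.

Let $u\in t^{-k}L$ and $gu\in L$. Since $g$ and $t^k$ are coprime, $u$ lies in the double dual of $L$. Hence $L^s$ is finite over $A_R$. For $P\in R(0)$ we have $g^kP=\sum_i\binom ki(\operatorname{ad}g)^i(P)\,g^{k-i}$ and $(\operatorname{ad}g)^k(P)\in t^kR(0)$. Thus $g^kPu\in L$, and $L^s$ is a lattice. The module $L^s/tL^s$ is torsion free by construction, and the cokernel of $L/tL\to L^s/tL^s$ is torsion. This gives the last claim.
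\end{proof}

\section{The case of irregular systems}\label{irregular}

In this section $n=1$. We put $K=A[t^{-1}]$, $\cK=A_E[t^{-1}]$ and $\hcK=A_{\hE}[t^{-1}]$.

As we just saw, an $R$-module with a lattice finite over $A_R$ is a connection in $(x,t)$, with $z=t^2\nabla_t$ and $\xi=t\nabla_x$. Conversely, suppose that a connection has a free $A_R$-lattice $L$ on which these two operators act, nilpotently modulo $(x,t)$. Then it is a holonomic $R$-module; compare \cite[\S4]{KaVi}. Indeed, form the Koszul complex on $R(0)\otimes_{A_R}L$ which identifies the two actions of $z$ and of $\xi$. Modulo $t$ it is a resolution of $L/tL$. So its zeroth homology has no $t$-torsion, and it equals $L$ by Lemma~\ref{finite} and Nakayama's lemma.

\begin{lem}\label{ck}
Let $M$ and $M'$ be $E$-modules with lattices finite over $A_E$. Suppose that the connections $M/xM$ and $M'/xM'$ become regular over $\C((t))$. Then every horizontal morphism $\hcK\otimes M\to\hcK\otimes M'$ maps $M$ to $M'$.
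\end{lem}

\begin{proof}
As $O_E$ is a discrete valuation ring, Lemma~\ref{saturation} provides free lattices. After multiplication by a power of $t$, the entries of the morphism form a vector $y=\sum_{k,j\ge0}y_{kj}x^kt^j$ which satisfies $t\partial_xy=Cy$ for a matrix $C$ over $A_E$. We must show that $y$ has entries in $A_E$.

Lattices over $A$ and over $\C[[t]]$ correspond to each other. So, in a suitable $K$-basis, $y(0,t)$ is a power series $\sum v_jt^j$ which solves $t\partial_tv=\Theta v$ with $\Theta$ over $A$. For suitable constants and large $j$ this gives $|v_j|\le\frac cj\sum_{i\ge1}b^i\,i!\,|v_{j-i}|$, and hence $|v_j|=O((2b)^jj!)$. Thus $y(0,t)$ has entries in $A$.

Now choose constants with $|C_{kj}|\le c\,b^{k+j}j!$ and $|y_{0j}|\le c\,b^jj!$, and put $a=\max(2b,8bc)$. We have
\[
(k+1)y_{k+1,j}=\sum_{k'\le k,\ j'\le j+1}C_{k'j'}\,y_{k-k',\,j+1-j'}.
\]
Since $j'!\,(k-k'+j+1-j')!/(k-k')!\le(k+j+1)!/k!$, induction on $k$ gives
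\[
|y_{kj}|\le c\,a^k(2b)^j\frac{(k+j)!}{k!}\le c\,(2a)^k(4b)^jj!\,.\qedhere
\]
\end{proof}

\begin{thm}\label{counter}
There is a holonomic $\hE$-module $\widehat M$, supported on the conormal bundles of the curves $z=0$ and $3z+x^3=0$, which is not isomorphic to $\hE\otimes_EM$ for any finitely generated $E$-module $M$.
\end{thm}

\begin{proof}
Put $\sigma=t^{1/5}$, $\theta=\sigma\partial_\sigma$ and
\[
\phi=\frac1t\Big(\frac{x^3}3-\frac{\sigma x^2}2\Big),\qquad M_1=\cK,\qquad M_2=\cK[\sigma]\,e^\phi .
\]
We have $t\phi_x=x^2-\sigma x$ and $t^2\phi_t=-x^3/3+2\sigma x^2/5$. So $M_1$ and $M_2$ are holonomic $E$-modules supported on the two conormal bundles. As $\phi$ vanishes at $x=0$, both have regular restriction to $x=0$. We will construct $\widehat M$ as an extension.

Define a $\C((\sigma))$-linear map $\red$ on polynomials in $x$ by $\red(1)=1$, $\red(x)=x$ and
\[
\red(x^{k+2})=\sigma\red(x^{k+1})-kt\red(x^{k-1}),\qquad k\ge0 .
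\]
Its kernel is the image of $\partial_x+\phi_x$. The element $\red(x^k)$ is a sum of at most $2^k$ terms $c\,\sigma^it^jx^\epsilon$, where $\epsilon\in\{0,1\}$, $i+3j+\epsilon=k$ and $|c|\le k^j\le e^kj!$. So $\red$ extends by continuity to $\C[[x,\sigma]][\sigma^{-1}]$, and it still kills the image of $\partial_x+\phi_x$. Moreover
\begin{equation}\label{red}
\red(\cK[\sigma])\subset K[\sigma]\oplus K[\sigma]x.
\end{equation}
Indeed, $A_E[\sigma]$ consists of the series whose coefficient of $x^k\sigma^l$ is at most $C^{k+l+1}\lfloor l/5\rfloor!$. Such a term contributes to $\sigma^m$ for $m=l+i+5j$, and then $k\le m+1$ and $j!\,\lfloor l/5\rfloor!\le\lfloor m/5\rfloor!$.

From $\theta\phi=-\frac53x^3\sigma^{-5}+2x^2\sigma^{-4}$ one computes
\[
\red(\theta\phi)=\tfrac53+\tfrac13\sigma^{-3}x,\qquad
\red(x\,\theta\phi)=-\tfrac13\sigma+\big(\tfrac{10}3+\tfrac13\sigma^{-2}\big)x .
\]
Let $\alpha=\sigma a+bx$ with $a,b\in\C((\sigma))$. Then $\red(\theta\alpha+\alpha\,\theta\phi)=0$ if and only if
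\[
b=(3\theta+8)a,\qquad \sigma^2(3\theta+10)(3\theta+8)a+(3\theta+9)a=0 .
\]
A solution is
\[
a=\sum_{j\ge0}c_j\sigma^{2j-3},\qquad c_0=1,\qquad c_{j+1}=-\frac{(6j-1)(6j+1)}{6(j+1)}\,c_j .
\]
Up to a power of $j$, the $|c_j|$ grow like $6^jj!$. Therefore $a\notin K[\sigma]$.

For this $\alpha$ choose $\beta\in\C((\sigma))[x]$ with $\theta(\alpha e^\phi)=\partial_x(\beta e^\phi)$. Put
\[
\widehat M=\hcK[\sigma]e^\phi\oplus\hcK v,\qquad\nabla_xv=\alpha e^\phi,\qquad\nabla_\theta v=\beta e^\phi .
\]
This connection is integrable. For large $m$ the lattice spanned by the $\sigma^ie^\phi$ and by $t^mv$ makes it a holonomic $\hE$-module. It is an extension of $\hcK\otimes M_1$ by $\hcK\otimes M_2$, so its restriction to $x=0$ is regular.

Suppose that $\widehat M=\hE\otimes_EM$. Then $M$ has the same support as $\widehat M$. By Lemma~\ref{finite} its lattices are finite over $A_E$ and $\widehat M=\hcK\otimes_\cK M$. By Lemma~\ref{ck} the extension comes from a sequence $0\to M_2\to M\to M_1\to0$, which is exact by faithful flatness. So $M$ contains an element $v+he^\phi$ with $h\in\hcK[\sigma]$. Applying $\nabla_x$ we get $\alpha+(\partial_x+\phi_x)h\in\cK[\sigma]$. Now \eqref{red} gives $a\in K[\sigma]$, a contradiction.
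\end{proof}

\section{Formal systems as meromorphic connections}\label{connections}

Let $M\in\rh(\tE)$, and let $L$ be a $\La$-lattice of $M$ with $\La$ in generic position. We put
\[
B=\C\{x,z\}\ \subset\ S=\C[[x,z]]\ \subset\ \tE(0).
\]

\begin{lem}\label{over S}
The lattice $L$ is finite over $S$. For every $j\in\Z$ we have $ft^jL\subset t^{j+1}L$, and the holomorphic vector fields tangent to $H$ preserve $t^jL$.
\end{lem}

\begin{proof}
If $v$ is tangent to $H$, the principal symbols of $f$ and of $tv$ lie in $I_\La$. This gives the last two claims.

By Lemma~\ref{finite} the module $L$ is $(x,z)$-adically separated. As $S$ is complete, it is enough to show that $L/(x,z)L$ is finite dimensional. Now $L/(x)L$ is a finite $\C[[t]]$-module. Its torsion is finite dimensional and stable under $z$. On the free quotient $\C[[t]]^r$ the operator $z$ has the form $t^2\partial_t+U(t)$. By Malgrange's formal index theorem \cite{M}, such an operator has finite dimensional cokernel.
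\end{proof}

We want to invert $f$ without losing any part of $M$. For this we use the Euler transform. For $\lambda\in\C$, conjugation by $\partial_z^\lambda$ is the quantized contact transformation
\[
\tau_\lambda(P)=\sum_{k\ge0}\binom\lambda k\frac{\partial^kP}{\partial z^k}\,t^k .
\]
It is the identity on principal symbols. Let $M^\lambda$ be the module $M$ with $P$ acting as $\tau_\lambda(P)$. It has the same $\La$-lattices as $M$.

\begin{lem}\label{twist}
For all $\lambda$ outside a countable set, $f$ acts injectively on $M^\lambda$.
\end{lem}

\begin{proof}
By Lemma~\ref{saturation} we may assume that $L/tL$ embeds in the finite dimensional vector space $V=\operatorname{Frac}(\C[[x]])\otimes L/tL$. The operator $t^{-1}f$ induces a linear endomorphism $\Theta$ of $V$. The function $f_z$ is invertible on $V$, because $f$ kills $V$ and $\Delta\in(f,f_z)$. So $\Theta+cf_z$ is invertible for all but finitely many $c\in\C$. Choose $\lambda$ so that $\lambda+\Z$ avoids the exceptions.

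A non-zero element of $M$ has the form $t^ju$ with $u\in L$ and $u\notin tL$. Then
\[
\tau_\lambda(f)\,t^ju=t^j\tau_{\lambda+j}(f)\,u\equiv t^{j+1}\big(\Theta+(\lambda+j)f_z\big)u\not\equiv0\pmod{t^{j+2}L}.\qedhere
\]
\end{proof}

By Lemma~\ref{over S}, $M[1/f]=L[1/f]$ is a finite $S[1/f]$-module. The operators $\partial_{x_j}$ and $\partial_z$ define a connection on it. At the generic point of a component of $f=0$ the logarithmic vector fields are generated by $f\partial_z$ and the $f_z\partial_{x_j}-f_{x_j}\partial_z$. These preserve $L$. So the following proposition applies to $M[1/f]$. Its proof occupies the next section.

\begin{prop}\label{descent}
Let $\widetilde N$ be a finite $S[1/f]$-module with a connection which is regular along each component of $f=0$. Then $\widetilde N\cong S\otimes_BN$ for a regular meromorphic connection $N$ over $B[1/f]$.
\end{prop}

Assume now that $f$ is injective on $M$, so that $M\subset M[1/f]=S\otimes_BN$. Choose a logarithmic lattice of $N$ at the generic point of each component of $H$, and let $G\subset N$ consist of the elements which lie in all of them. This is a finite $B$-module with $G[1/f]=N$, stable under the vector fields tangent to $H$. After multiplying $G$ by a power of $f$ we have, for some $c$,
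\begin{equation}\label{sandwich}
SG\subset L\subset f^{-c}SG .
\end{equation}

\begin{prop}\label{quotient}
Every $M\in\rh(\tE)$ is a quotient of $\tE\otimes_EM_0$ for some $M_0\in\rh(E)$.
\end{prop}

\begin{proof}
The statement is invariant under quantized contact transformations. So we may assume that $\La$ is in generic position and, by Lemma~\ref{twist}, that $f$ is injective on $M$. Take $G$ as in \eqref{sandwich}. The $\cD_{X,0}$-module $N_0=\cD_{X,0}G$ is contained in both $N$ and $M$. By Theorem~\ref{kk}(a), $M_0=E\otimes_{\cD_{X,0}}N_0$ lies in $\rh(E)$.

Let $L'$ be the image of $L$ in the cokernel of $\tE\otimes_EM_0\to M$. By \eqref{sandwich} it is killed by $f^c$. If $g\in S$ kills $t^kL'$, then $g_z=[\partial_z,g]$ kills $t^{k+1}L'$. Some $z$-derivative of $f^c$ is a non-zero constant. Hence $L'=0$, and the cokernel vanishes.
\end{proof}

\section{Proof of Proposition~\ref{descent}}\label{descent section}

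The ingredients of this proof are known. The first step adapts Andr\'e's proof of Deligne's regularity criterion \cite{An}, and the second uses Deligne's canonical extension.

Let $\fm\subset B$ be the maximal ideal. By Hironaka's theorem there is a projective morphism $\pi:Y\to\operatorname{Spec}B$ with the following properties. The scheme $Y$ is regular, $\pi$ is an isomorphism where $f\ne0$, the preimage $D=\bigcup D_i$ of $H$ is a divisor with simple normal crossings, and $\fm\cO_Y$ is invertible. We write $Y_0$ for the special fiber and $Y^{an}$ for the associated germ of a complex manifold along $Y_0$. The base changes to $S$ are denoted by $\widetilde Y$ and $\widetilde D_i$. They are regular, and $\widetilde Y$ has the same closed points and the same completed local rings there as $Y$. Near a closed point we use coordinates $y_1,\dots,y_{n+1}$ in which $D$ is a union of coordinate hyperplanes.

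A finite module with a connection is locally free \cite[\S1.2]{Ke}. So $\widetilde N$ is a vector bundle on the complement of $\bigcup\widetilde D_i$.

\subsection{Regularity along the exceptional divisors}
Apply Theorem~\ref{turrittin} over the completion of the function field along $\widetilde D_i$. Let $\rho_i\ge0$ be the largest pole order of a function $\phi$ which occurs, and put $Z=\sum\rho_iD_i$. By hypothesis $Z$ is exceptional for $\pi$. We claim that $Z=0$.

The sum of the stable lattices in the $V_\phi$ defines a valuation $\nu_i$ on the completion of $\widetilde N$ along $\widetilde D_i$, extending the order of vanishing of functions. For every logarithmic vector field $v$ we have
\begin{equation}\label{valuation}
\nu_i(vu)\ge\nu_i(u)-\rho_i .
\end{equation}
Let $\mathcal F$ be the sheaf on $\widetilde Y$ of sections of $\widetilde N$ on which all the $\nu_i$ are non-negative. It is a coherent extension of $\widetilde N$. Choose $m>0$ so that $mZ$ is integral, and let $g$ be a local equation of $mZ$. By \eqref{valuation}, $gP$ preserves $\mathcal F$ for every logarithmic differential operator $P$ of order at most $m$.

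Suppose that $\rho_i>0$, that $D_i$ is given locally by $y_1=0$, and put $\delta=y_1\partial_{y_1}$. Since $\delta(\cO)\subset y_1\cO$, the operator $g\delta^m$ induces an $\cO$-linear endomorphism of $\mathcal F/y_1\mathcal F$. A change of coordinates changes $\delta$ by $y_1$ times a logarithmic vector field, and this does not affect the endomorphism. We obtain a global homomorphism
\[
\Phi:\mathcal F|_{\widetilde D_i}\longrightarrow\mathcal F|_{\widetilde D_i}\otimes\cO(mZ).
\]

It is not nilpotent at the generic point. To see this, consider the sum of those $e^\phi\otimes V_\phi$ for which $\phi$ has pole order $\rho_i$. It is Galois stable, so it is defined over the completed function field. On it we have $\nu_i(\delta u)=\nu_i(u)-\rho_i$, so $g\delta^m$ preserves $\nu_i$. An element $u$ of this sum with $0\le\nu_i(u)<1$ is therefore killed by no power of $\Phi$.

Hence $\operatorname{tr}\Phi^j\ne0$ for some $j>0$. This trace has no poles, because $\widetilde D_i$ is normal and $\mathcal F$ is coherent. By flat base change, $\cO(jmZ)|_{D_i}$ has a non-zero section $s_i$.

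Now suppose that $Z\neq0$, and let $d\le n-1$ be the dimension of its image. We work in $Y^{an}$, over a neighborhood of a general point of a $d$-dimensional component of this image. Cut by the preimages of $d$ general hyperplanes and by $n-1-d$ general relatively very ample divisors. The result is a smooth surface $\Sigma$ on which $\pi$ is generically finite. The divisor $Z|_\Sigma$ is non-zero and effective, and it is supported on compact curves contracted by $\pi$. So $(Z|_\Sigma)^2<0$ by \cite{G2}. On the other hand, by generality no component of $D_i\cap\Sigma$ lies in the zero set of $s_i$. So $Z$ has non-negative degree on each component of $Z|_\Sigma$, and $(Z|_\Sigma)^2\ge0$. This contradiction shows that $\widetilde N$ is regular along every $\widetilde D_i$.

\subsection{Convergence}
Along each $\widetilde D_i$ there is a unique logarithmic lattice whose residue has eigenvalues with real part in $[0,1)$. These lattices define a reflexive extension $\cG$ of $\widetilde N$ to $\widetilde Y$. At a closed point the completion of $\cG$ agrees in codimension one with the span of the basis of Theorem~\ref{gl}, and so it equals that span. Thus $\cG$ is a vector bundle with a logarithmic connection.

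Consider on $Y_0$, with its classical topology, the sheaves
\[
\widehat\cO=\varprojlim\cO_{Y^{an}}/\fm^k\cO_{Y^{an}},\qquad\widehat\cG=\varprojlim(\cG/\fm^k\cG)^{an}.
\]
Locally $\fm\cO_Y$ is generated by a monomial. So logarithmic vector fields act on both sheaves, and a germ of $\widehat\cO$ is determined by its Taylor series.

Fix a point of $Y_0$ and a basis of $\cG$ near it. Take a coordinate polydisc $V$ around the point such that the basis is defined on $V\cap Y_0$. Let $T\in GL_r(\C[[y]])$ transform it into the basis of Theorem~\ref{gl}. Then $\vartheta T=T\Theta^0-\Theta T$, where $\Theta^0$ is constant and $\Theta$ has entries in $\widehat\cO(V\cap Y_0)$. Modulo $\fm^k$ the matrix $\Theta$ lifts to a holomorphic matrix on $V$. By Lemma~\ref{euler}, $T$ converges on $V$ modulo $\fm^k$ for every $k$, and the same holds for $T^{-1}$. Hence $\widehat\cG$ has local bases in which the connection matrix is convergent and logarithmic.

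The transition matrix between two such bases is horizontal. At any point of the overlap its Taylor series satisfies an equation as in Lemma~\ref{euler} with $J=0$, so it converges. As $Y_0$ is compact, the bases define a holomorphic vector bundle $\cG'$ with a logarithmic connection on a neighborhood of $Y_0$. Its completion is $\widehat\cG$.

The $B$-module $(\pi_*\cG')_0$ is finite by Grauert's theorem. Grauert's comparison theorem \cite{G1}, GAGA, and the theorem on formal functions give
\[
S\otimes_B(\pi_*\cG')_0=\varprojlim\Gamma(Y_0,\cG'/\fm^k\cG')=\varprojlim\Gamma(\widetilde Y,\cG/\fm^k\cG)=\Gamma(\widetilde Y,\cG).
\]
For large $a$ the vector fields $f^a\partial_{x_j}$ and $f^a\partial_z$ are logarithmic on $Y$, so they commute with these identifications. Put $N=(\pi_*\cG')_0[1/f]$. This is a regular meromorphic connection, and $S\otimes_BN=\widetilde N$. \qed

\section{Restriction to lines and convergence of morphisms}\label{lines}

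In this section we prove that the second functor in \eqref{functors} is fully faithful. We first need a differential equation in $x$ for the truncations $L/t^kL$.

Let $\La$ be in generic position. Where $\Delta\neq0$, let $u_1(x),\dots,u_d(x)$ be the roots of $f$. By Hermite interpolation there is a unique polynomial $h_j$ in $z$ of degree less than $2d$ such that
\begin{equation}\label{hermite}
h_j\equiv\partial u_i/\partial x_j\pmod{(z-u_i)^2}\qquad\text{for all }i.
\end{equation}
Its coefficients lie in $\cO(W)[1/\Delta]$. Put $v_j=\partial_{x_j}+h_j\partial_z$. After multiplication by a power of $\Delta$ these are holomorphic vector fields tangent to $H$. So, for every $\La$-lattice $L$, they define a connection in $x$ on $(L/t^kL)[1/\Delta]$. It need not be integrable. Finite modules with such a connection over $\C[[x]][1/\Delta]$ or $\C\{x\}[1/\Delta]$ are still projective, since their Fitting ideals are stable under differentiation.

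\begin{lem}\label{regular on lines}
Let $L$ be a $\La$-lattice of $M\in\rh(\tE)$, and suppose that $f$ is injective on $M$. Let $\gamma(s)=sw$ be a line on which $\Delta$ does not vanish identically. Then the connection $\gamma^*(L/t^kL)[1/s]$ over $\C((s))$ is regular for every $k$.
\end{lem}

\begin{proof}
Take $N$ and $G$ as in \eqref{sandwich}. As $f^kL\subset t^kL$, the module $L/t^kL$ is a subquotient of $f^{-c}SG/f^kSG$. By projectivity, $\gamma^*$ is exact on these modules once $\Delta$ is inverted. So it suffices to treat the convergent modules $f^aG/f^{a+1}G$. After renaming $f^aG$ we may consider $G/fG$.

The module $(G/fG)[1/\Delta]$ is projective over $\C\{x\}[1/\Delta]$, and hence over the \'etale algebra $(B/f)[1/\Delta]$. Also $f$ is not a zero divisor on $G$. So $G$ is locally free along $H$ where $\Delta\ne0$.

After a ramification of $s$ we can write $f(\gamma(s),z)=\prod(z-u_i(s))$ with $u_i\in\C\{s\}$. The connection $\gamma^*(G/fG)[1/s]$ is then a direct sum, with one summand for each root. Fix $i$ and put
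\[
\Gamma(s,y)=\big(\gamma(s),\,u_i(s)+s^my\big).
\]
For large $m$ the function $f\circ\Gamma$ is the product of $y$, a power of $s$, and a unit. By Theorem~\ref{deligne}, $\Gamma^*N$ has a free $\C\{s,y\}$-lattice $G'$ stable under $s\partial_s$ and $y\partial_y$.

Let $G''$ be the localization of $\Gamma^*G$ at the prime $(y)$. By local freeness it is a lattice in the localization of $\Gamma^*N$, and the $i$-th summand is $G''/yG''$. The vector field $\delta=s\partial_s-my\partial_y$ maps under $\Gamma$ to $s(\sum\gamma_j'\partial_{x_j}+u_i'\partial_z)$. By \eqref{hermite} this differs from $s\sum\gamma_j'v_j$ by a multiple of $yf\partial_z$, with a coefficient which is regular at $(y)$. So $\delta$ preserves $G''$ and induces $s\nabla_s$ on $G''/yG''$.

For large $a$, therefore, $G''/yG''$ is a subquotient of $(y^{-a}G'/y^{a}G')[1/s]$, compatibly with $\delta$. The module $y^{-a}G'/y^{a}G'$ is finite over $\C\{s\}$ and stable under $\delta$. So the summand is regular.
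\end{proof}

\begin{prop}\label{full}
The functor $\rh(\hE)\to\rh(\tE)$ is fully faithful.
\end{prop}

\begin{proof}
Let $M,M'\in\rh(\hE)$ have $\La$-lattices $L,L'$ for a common $\La$. We denote extension of scalars by a tilde. After a quantized contact transformation we may assume that $\La$ is in generic position and, by Lemma~\ref{twist}, that $f$ is injective on $\widetilde M$ and $\widetilde M'$. By Lemma~\ref{finite}, $\widetilde L$ is the completion of the finite $\hcA_{W,0}$-module $L$. In particular $M\subset\widetilde M$, and the functor is faithful. If $n=0$ then $M=\widetilde M$, so let $n\geq1$.

Let $\varphi:\widetilde M'\to\widetilde M$ be $\tE$-linear. Multiplying $L$ by a power of $t$, we may assume that $\varphi(\widetilde L')\subset\widetilde L$. We must show that $\varphi(u)\in L$ for $u\in L'$. By Lemma~\ref{saturation} there is an injective linear map $\ell:L\to\hcA_{W,0}^{\,r}$. Its completion $\widetilde\ell$ is injective, and $\widetilde\ell(\widetilde L)\cap\hcA_{W,0}^{\,r}=\ell(L)$, both by faithful flatness. Write
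\[
\widetilde\ell(\varphi(u))=\sum_{j\ge0}g_j(x)t^j,\qquad g_j\in\C[[x]]^r .
\]
It suffices to show that all the $g_j$ converge on one neighborhood of the origin.

Shrink $W$ so that $L$ and $L'$ are the stalks of coherent $\hcA_W$-modules $\cL$ and $\cL'$, the direct images of sheaves of $\La$-lattices, and so that $\ell$ and $u$ are defined on $W$. For every $k$ the coherent $\cO_W$-modules $\cL/t^k\cL$ and $\cL'/t^k\cL'$ carry the connection given by the $v_j$. Its poles lie on $\Delta=0$.

Let $V$ be a small neighborhood of a vector at which the lowest homogeneous part of $\Delta$ is not zero. There is an $\varepsilon>0$ such that $sw\in W$ and $\Delta(sw)\ne0$ for all $w\in V$ and $0<|s|<\varepsilon$. Neither $V$ nor $\varepsilon$ depends on $k$.

Fix $w\in V$ and put $\gamma(s)=sw$. The pull-backs of $\cL'/t^k\cL'$ and $\cL/t^k\cL$ define meromorphic connections on the disc $|s|<\varepsilon$ whose only pole is at $s=0$. They are regular there by Lemma~\ref{regular on lines}. The map $\varphi$ is $\C[[x]]$-linear and commutes with vector fields, so it induces a formal horizontal morphism between them. This morphism converges. Being horizontal, it continues to the whole punctured disc. We apply it to $u$ and then apply $\ell$. It follows that $g_j(sw)$ converges for $|s|<\varepsilon$ and $j<k$.

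As $k$ and $w$ were arbitrary, Lemma~\ref{hartogs} shows that all the $g_j$ are holomorphic on the same ball $W'$.
\end{proof}

\section{Comparison theorems}\label{main section}

We can now put the pieces together, first for germs and then for sheaves.

\begin{thm}\label{germs}
The functors $\rh(E)\to\rh(\hE)\to\rh(\tE)$ are equivalences of categories.
\end{thm}

\begin{proof}
They are fully faithful by Theorem~\ref{kk}(b) and Proposition~\ref{full}. So it suffices to show that their composite is essentially surjective. Let $M\in\rh(\tE)$. By Proposition~\ref{quotient} there is a surjection $\tE\otimes M_0\to M$ with $M_0\in\rh(E)$. Its kernel lies in $\rh(\tE)$. A second application of the proposition gives an exact sequence
\[
\tE\otimes_EM_1\longrightarrow\tE\otimes_EM_0\longrightarrow M\longrightarrow0
\]
with $M_1\in\rh(E)$. By fullness the first arrow comes from a morphism $M_1\to M_0$. The cokernel of that morphism lies in $\rh(E)$, and its extension of scalars is $M$.
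\end{proof}

\begin{thm}\label{main}
Let $X$ be a complex manifold and let $\Omega\subset T^*X$ be open and disjoint from the zero section. Then $\cM\mapsto\hcE_X\otimes_{\cE_X}\cM$ is an equivalence from the category of regular holonomic $\cE_X|_\Omega$-modules to the category of regular holonomic $\hcE_X|_\Omega$-modules. The same holds for the bounded derived categories of complexes with regular holonomic cohomology.
\end{thm}

\begin{proof}
By Theorem~\ref{kk}(b) the functor is fully faithful on every open subset of $\Omega$. Let $\widehat\cM$ be a regular holonomic $\hcE_X|_\Omega$-module. An isomorphism between stalks of coherent modules extends to a neighborhood. So Theorem~\ref{germs} gives an open cover by sets $\Omega_i$, regular holonomic $\cE_X|_{\Omega_i}$-modules $\cM_i$, and isomorphisms $\hcE_X\otimes\cM_i\cong\widehat\cM|_{\Omega_i}$. The resulting formal isomorphisms on the overlaps come from unique convergent ones. By uniqueness these satisfy the cocycle condition, and the $\cM_i$ glue.

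On derived categories the functor is fully faithful by Theorem~\ref{kk}(b) and d\'evissage. Its essential image is then a triangulated subcategory which contains all regular holonomic modules, so it is everything.
\end{proof}

\begin{rmk}
The proof is local and invariant under quantized contact transformations. So the theorem also holds on any complex contact manifold, for Kashiwara's canonical quantization \cite{K2} and its formal version.
\end{rmk}

\begin{rmk}
Let us return to the problem which motivated \cite{TV}. Let $\La\subset\Omega$ be a closed conic Lagrangian variety and let $Y\subset\La$ be a closed analytic subset of codimension at least three in $\La$. Let $\cM$ be a regular holonomic $\cE_X$-module on $\Omega\setminus Y$ supported on $\La$. It has a global lattice \cite[Theorem 5.1.6]{KK}. By the formal extension theorem \cite[Theorem 1.4]{KaVi}, $\hcE_X\otimes\cM$ extends to a holonomic module on $\Omega$ supported on $\La$.

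This extension is regular. Indeed, near a point of $Y$ put $\La$ in generic position and take any lattice $\cL$. Let $\mathcal J$ be the sheaf of operators of order at most one whose symbol of order one vanishes on $\La$. The increasing sequence of lattices $\mathcal J^k\cL$ is locally stationary outside $Y$. So for large $k$ the quotient $\mathcal J^{k+1}\cL/\mathcal J^k\cL$ has nowhere dense support in $\La$ near our point, and Lemma~\ref{saturation} produces a $\La$-lattice.

By Theorem~\ref{main} the extension is convergent, and its convergent model restricts to $\cM$. Thus the codimension-three theorem for regular holonomic systems follows from its formal version, without Quillen's conjecture, Bungart's theorem, or Conjecture~1.8 of \cite{KaVi}.
\end{rmk}

\end{document}
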